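\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Main theorem}[equation]{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\title[Wahl's theorem on Moishezon manifolds]{Wahl's theorem and foliations of rank two\\ on Moishezon manifolds of Picard number one}
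\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Mori--Sumihiro and Wahl, a projective manifold with a nonzero vector field vanishing on an ample divisor is a projective space. We remove the projectivity assumption in Picard number one: a Moishezon manifold of Picard number one with a nonzero vector field vanishing on a divisor is a projective space. We also prove the Kobayashi--Ochiai theorem for foliations of rank two on these manifolds. No hypothesis is made on the dimension, on the singularities of the foliation, or on nefness. Weak factorization provides a substitute for Kodaira vanishing.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a compact complex manifold of dimension $n$. A \emph{foliation} on $X$ is a saturated subsheaf $\cF\subset T_X$ closed under the Lie bracket. A vector field vanishing on a divisor $D$ spans a foliation of rank one containing $\cO_X(D)$. More generally, a foliation of rank $k$ is described by a nonzero section of $\wedge^kT_X\otimes(\det\cF)^{-1}$. This paper concerns the restrictions that the positivity of $\det\cF$ imposes on $X$ when $X$ is not known to be K\"ahler.

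For projective $X$, these restrictions are well understood. Shigefumi Mori and Hideyasu Sumihiro characterized $\PP^n$ by a vector field vanishing on an ample divisor (\cite{MS}), and Jonathan Wahl proved the case $k=1$ of the next theorem (\cite{Wa}). The general case is due to Carolina Araujo, St\'ephane Druel and S\'andor Kov\'acs.

\begin{theorem}[\cite{Wa} and \cite{ADK}]\label{projective case}
Let $X$ be a projective manifold of dimension $n$ and let $A$ be an ample line bundle. If $H^0(X,\wedge^kT_X\otimes A^{-k})\neq0$ for some $0<k<n$, then $(X,A)\cong(\PP^n,\cO(1))$.
\end{theorem}

Moishezon manifolds of Picard number one are the first place to look for a non-K\"ahler version. They occur as smooth limits of Fano manifolds of Picard number one, and all their nonzero effective divisors are big. However, these divisors can have negative degree on curves, even when $-K_X$ is big (\cite{Ko91}). Kodaira's vanishing theorem then does not apply, and rational curves of degree one can break.

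J\'anos Koll\'ar (\cite{Ko91}) and Iku Nakamura (\cite{Na87}, \cite{Na91}) studied which characterizations of $\PP^n$ survive in this setting. Their theorems assume either a small dimension or the existence of many sections of a line bundle. Yum-Tong Siu proved that a smooth limit of $\PP^n$ is $\PP^n$ (\cite{Si}). To our knowledge, it has remained open whether Wahl's theorem holds for Moishezon manifolds of Picard number one. We show that it does, together with its analogue for foliations of rank two.

\begin{Main theorem}[Theorem \ref{main}]
Let $X$ be a Moishezon manifold of dimension $n$ and Picard number one. Let $\cF$ be a foliation of rank $k\in\{1,2\}$, where $k<n$. Suppose that $\det\cF\cong A^{\iota}$ for a big line bundle $A$ and an integer $\iota\geq k$. Then $\iota=k$, $(X,A)\cong(\PP^n,\cO(1))$, and $\cF$ is given by the projection from a linear subspace $\PP^{k-1}$.
\end{Main theorem}

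In particular, a manifold in Fujiki's class $\mathcal C$ with $b_2=1$ that has a nonzero vector field vanishing on a divisor is a projective space (Corollary \ref{vector fields}). Siu's theorem follows by semicontinuity. Our method does not reach ranks $k\geq3$, for the reason given in Remark \ref{higher rank}.

The study of $X$ through the family of leaves follows Fedor Bogomolov and Michael McQuillan (\cite{BM}), Druel (\cite{Dr}), and Araujo and Druel (\cite{AD}). We show that the general leaves pass through a common subvariety $B$ of dimension $k-1$. Transversally to $B$, the foliation is radial in the sense of \cite{MP}. In rank two, the reduction to a transversal slice is an instance of Ivan Kupka's phenomenon (\cite{Ku}). The linearizing coordinates then extend to $n-k+1$ global divisors.

On a projective manifold, ampleness would force these divisors to have connected intersection. On a Moishezon manifold, they might also meet far from $B$, along a set that no general leaf sees. To exclude this, we attach to a root of $K_X$ a line bundle on every smooth birational model, by rounding fractional multiples of log discrepancies. We compare the cohomology of these bundles through weak factorization (\cite{AKMW}, \cite{Wl}), as Lev Borisov and Anatoly Libgober did for elliptic genera (\cite{BL}), and compute it on the family of leaves. The last step is a version of the argument of Shoshichi Kobayashi and Takushiro Ochiai (\cite{KO}).

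Section \ref{section1} collects facts on Moishezon manifolds and on the algebraicity of leaves. Section \ref{section2} describes the leaves and constructs the divisors. Section \ref{section3} contains the vanishing theorem, and Section \ref{section4} deduces the main theorem and its corollaries.

All manifolds are connected and complex. Moishezon manifolds are regarded as smooth proper algebraic spaces whenever convenient (\cite{Ar}).

\section{Moishezon manifolds and foliations}\label{section1}

\subsection{Moishezon manifolds}

\begin{definition}
A compact complex manifold $X$ is \emph{Moishezon} if it is bimeromorphic to a projective manifold. Its \emph{Picard number} is the rank of the image of $c_1\colon\Pic(X)\to H^2(X,\mathbb Q)$.
\end{definition}

By \cite{Mo}, there is a composition $\mu\colon\tilde X\to X$ of blowups along smooth centers with $\tilde X$ projective. Assume that $X$ has Picard number one. Every nonzero effective divisor meets the image of a general complete intersection curve of $\tilde X$ positively. Hence the classes of all such divisors lie on one ray, and they are all big. We say that a curve has \emph{positive degree} if its intersection with this ray is positive. By Kodaira's lemma on $\tilde X$, this holds for every irreducible curve not contained in a certain proper closed subset of $X$.

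\begin{lemma}\label{constant}
Let $X$ be a Moishezon manifold of Picard number one and let $C\subset X$ be a curve of positive degree. A meromorphic function on $X$ that is holomorphic at every point of $C$ is constant.
\end{lemma}

\begin{proof}
Its polar divisor is disjoint from $C$, and therefore zero.
\end{proof}

\begin{lemma}\label{Picard}
Let $X$ be a uniruled Moishezon manifold of Picard number one. Then $H^i(X,\cO_X)=0$ for $i>0$, and $\Pic(X)=\ZZ L$ for a big line bundle $L$.
\end{lemma}

\begin{proof}
Let $\tilde X\dashrightarrow T$ be the maximal rationally connected fibration (Section IV.5 of \cite{Ko96}). A very general fiber $\Phi$ is compact of positive dimension and contains every rational curve that meets it. The fibers of $\mu$ are connected by chains of rational curves, so $\mu^{-1}(\mu(\Phi))=\Phi$. Thus a rational function on $T$ that is regular at the image of $\Phi$ defines a meromorphic function on $X$ that is holomorphic along $\mu(\Phi)$. It is constant by Lemma \ref{constant}, and so $T$ is a point.

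It follows that $\tilde X$ is simply connected and $H^i(\tilde X,\cO)=0$ for $i>0$. Both properties pass to $X$. Hence $\Pic(X)=H^2(X,\ZZ)$ is torsion-free of rank one.
\end{proof}

\subsection{Foliations}

For a movable curve class $\alpha$ on a projective manifold, let $\mu_{\alpha,\min}$ denote the least $\alpha$-slope of a nonzero torsion-free quotient of a sheaf. We use two results of Fr\'ed\'eric Campana and Mihai P\u{a}un.

\begin{theorem}[Theorems 1.1 and 1.2 of \cite{CP}, with \cite{BDPP}]\label{CP}
Let $\mathcal G$ be a foliation on a projective manifold $Y$.
\begin{enumerate}
\item[\rm(1)] If $(\det\mathcal G)^{-1}$ is not pseudoeffective, then $Y$ is uniruled.
\item[\rm(2)] If $\mu_{\alpha,\min}(\mathcal G)>0$ for a movable class $\alpha$, then the leaves of $\mathcal G$ are algebraic and the closure of a general leaf is rationally connected.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{algebraic}
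Let $X$ be a Moishezon manifold of Picard number one and let $\cF$ be a foliation of rank $k\in\{1,2\}$ with $\det\cF$ big.
\begin{enumerate}
\item[\rm(1)] The manifold $X$ is uniruled. Hence $\Pic(X)=\ZZ L$ and $\det\cF=L^\iota$ with $\iota>0$.
\item[\rm(2)] If $k=2$, assume that $\cF$ has no subsheaf isomorphic to $L^j$ with $j\geq\iota$. Then the leaves of $\cF$ are algebraic and the closure of a general leaf is rationally connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde\cF$ be the induced foliation on $\tilde X$. The class $-c_1(\tilde\cF)$ is not pseudoeffective, since its pushforward $-c_1(\cF)$ is a negative multiple of a big class. This gives (1).

A free rational curve through a general point of $\tilde X$ maps to a free rational curve on $X$. The evaluation map of the deformations of the latter is a submersion. Thus a general deformation avoids the image of the exceptional locus of $\mu$, which has codimension at least two (compare Proposition II.3.7 of \cite{Ko96}). These curves lift to a covering family on $\tilde X$. Its class $\alpha$ is orthogonal to the exceptional divisors, and $d=\mu^*L\cdot\alpha>0$.

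The $\alpha$-degree of $\tilde\cF$ is $\iota d$. When $k=2$, every subsheaf of rank one has $\alpha$-degree at most $(\iota-1)d$. Hence $\mu_{\alpha,\min}(\tilde\cF)>0$, and Theorem \ref{CP} gives (2).
\end{proof}

\section{Families of leaves}\label{section2}

Throughout this section, $X$ is a Moishezon manifold of dimension $n$ with $\Pic(X)=\ZZ L$, where $L$ is big, and $K_X=L^{-r}$. The foliation $\cF$ has rank $k\in\{1,2\}$ with $k<n$, and $\det\cF=L^\iota$ with $\iota\geq k$. Its general leaves are assumed to be algebraic with rationally connected closures. Let $\pi\in H^0(X,\wedge^kT_X\otimes L^{-\iota})$ define $\cF$, and put $m=n-k+1\geq2$.

Let $\varphi\colon X\dashrightarrow Q$ be a dominant rational map whose general fibers are the leaves. Normalize the closure of the generic fiber and, if $k=2$, take the minimal resolution. After shrinking $Q$ to a smooth affine variety, we obtain a smooth projective morphism $\cZ\to Q$ and a birational morphism
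\[
e\colon\cZ\longrightarrow X .
\]
Each fiber $\cZ_q$ is the normalization ($k=1$), or the minimal resolution of the normalization ($k=2$), of a leaf closure $\Lambda_q$. So it is $\PP^1$ or a rational surface. We shrink $Q$ freely. In particular, we assume that $e^*L$ is big on every fiber, that the ramification divisor $R$ of $e$ contains no fiber, and that every component of $R$ dominates $Q$.

\begin{proposition}\label{linear leaves}
We have $\iota=k$. After shrinking $Q$, there is an isomorphism $\cZ\cong\PP^k\times Q$ over $Q$ and a hyperplane $H\subset\PP^k$ such that, with $E=H\times Q$,
\begin{enumerate}
\item[\rm(1)] $e^*L$ restricts to $\cO(1)$ on the fibers;
\item[\rm(2)] $e$ is \'etale outside $E$;
\item[\rm(3)] $\pi$ lifts to a section $\tilde\pi$ of $\wedge^kT_{\cZ/Q}\otimes e^*L^{-k}$ with zero divisor $E$.
\end{enumerate}
\end{proposition}

The proof rests on two lemmas.

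\begin{lemma}\label{lifting}
Local sections of $\cF$ lift to holomorphic sections of $T_{\cZ/Q}$, and $\pi$ lifts to a holomorphic section $\tilde\pi$ of $\wedge^kT_{\cZ/Q}\otimes e^*L^{-\iota}$.
\end{lemma}

\begin{proof}
The lifts are meromorphic with poles in $R$, so it suffices to check that they are holomorphic on the fibers. Vector fields on $\Lambda_q$ lift to the normalization by \cite{Se}, and from a normal surface to its minimal resolution by Proposition 1.2 of \cite{BW}. This proves the first statement, and the second when $k=1$.

Let $k=2$. By Proposition 4.5 of \cite{ADK}, which is a local statement, the map $\Omega^2_{\Lambda_q}\to L^{-\iota}|_{\Lambda_q}$ defined by $\pi$ extends to the normalization. Hence the divisor $E_q$ of $\tilde\pi|_{\cZ_q}$ has effective pushforward to the normalization. Over the normalization, $-E_q$ is numerically equivalent to $K_{\cZ_q}$, which is relatively nef. The negativity lemma (Lemma 3.39 of \cite{KM}) gives $E_q\geq0$.
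\end{proof}

Let $E$ be the zero divisor of $\tilde\pi$. We may assume that $E$ contains no fiber.

Locally on $X$, we trivialize $L$ and fix a volume form $\Omega$. We write $\dv$ for the divergence with respect to $\Omega$ on $X$, and with respect to $e^*\Omega$ on $\cZ$. When $k=2$, the formula
\begin{equation}\label{modular}
\eta(f)=\dv\bigl(\pi(df,\cdot)\bigr)
\end{equation}
defines a holomorphic vector field $\eta$, the modular vector field of $\pi$ (\cite{We}). It kills the local first integrals of $\cF$, so it is a section of $\cF$. Its lift $\tilde\eta$ is given by the same formula with $\tilde\pi$ in place of $\pi$.

\begin{lemma}\label{etale}
The morphism $e$ is \'etale outside $E$.
\end{lemma}

\begin{proof}
Suppose that a component of $R$ is not contained in $E$. At a general point of it, take coordinates $(u,q)$ if $k=1$ and $(u,y,q)$ if $k=2$, where $q$ is a coordinate system on $Q$ and the component is $\{u=0\}$. Then $e^*\Omega$ is $u^a$ times a volume form, with $a\geq1$. We have $\tilde\pi=b\,\partial_u$ or $\tilde\pi=b\,\partial_y\wedge\partial_u$ for a unit $b$. Thus
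\[
\dv(b\,\partial_u)=\frac{ab}{u}+(\text{a holomorphic function})
\]
has a pole. If $k=1$, this function is $e^*(\dv\pi)$, which is holomorphic. If $k=2$, it is $\tilde\eta(y)$, which is holomorphic by Lemma \ref{lifting}. Both cases are contradictory.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear leaves}]
Let $g$ be a nonconstant regular function on $Q$. By Lemma \ref{etale}, $g\circ\varphi$ is holomorphic at every point of $e(\cZ\setminus E)$. By Lemma \ref{constant}, every curve $\Gamma\subset\cZ_q$ with $e^*L\cdot\Gamma>0$ therefore meets $E$. If $\Gamma$ is a general member of a covering family of irreducible curves on $\cZ_q$, we get
\begin{equation}\label{degree}
-K_{\cZ_q}\cdot\Gamma=\iota\,(e^*L\cdot\Gamma)+E\cdot\Gamma\geq\iota+1\geq k+1 .
\end{equation}
A rational surface other than $\PP^2$ is covered by the fibers of a ruling, which have anticanonical degree two. Hence $\cZ_q\cong\PP^k$ in both cases. For a line $\Gamma$, equality holds throughout (\ref{degree}). So $\iota=k$, $e^*L\cdot\Gamma=1$ and $E_q$ is a hyperplane. Then $\cO(E)$ identifies $\cZ$ with the projectivization of a vector bundle on $Q$, and $E$ with a subbundle. We trivialize both by shrinking $Q$.
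\end{proof}

Write $R=aE$ with $a\geq0$, and let $B\subset X$ be the closure of $e(E)$.

\begin{proposition}\label{radial}
We have $\dim B=k-1$. Let $z\in E$ be general and let $p=e(z)$. There are positive integers $w_1,\dots,w_m$ and coordinates centered at $p$, denoted by $(x_1,\dots,x_m)$ if $k=1$ and by $(x_1,\dots,x_m,y)$ if $k=2$, such that
\begin{enumerate}
\item[\rm(1)] $\sum w_ix_i\partial_{x_i}$ is a section of $\cF$, and so is $\partial_y$ if $k=2$;
\item[\rm(2)] $B=\{x_1=\dots=x_m=0\}$ near $p$;
\item[\rm(3)] $e^*x_i$ vanishes to order $w_i$ along $E$, and $a=\sum w_i-1$.
\end{enumerate}
\end{proposition}

For this we need a local statement about vector fields.

\begin{lemma}\label{local}
Let $e'\colon(\CC^m,0)\to(\CC^m,0)$ be a holomorphic germ, with coordinates $(u,q)\in\CC\times\CC^{m-1}$ on the source, whose Jacobian is $u^a$ times a unit. Let $\theta$ be a holomorphic vector field on the target that lifts to $\tilde\theta=h\,u\partial_u$, where $h$ is holomorphic and $h(0)=1$.
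\begin{enumerate}
\item[\rm(1)] Let $g$ be a meromorphic germ on the target. If $g(e'(u,q))=f(e'(0,q))$ for some holomorphic germ $f$, then $g$ is holomorphic.
\item[\rm(2)] If $e'(0,q)=0$ for all $q$, then $\theta=\sum w_ix_i\partial_{x_i}$ in suitable holomorphic coordinates, with positive integers $w_i$. Moreover, $x_i\circ e'$ vanishes to order $w_i$ along $\{u=0\}$, and $a=\sum w_i-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h_0(q)=h(0,q)$. After replacing $u$ by $u\exp\int_0^u\bigl(h_0(q)/h(s,q)-1\bigr)\,ds/s$, we have $\tilde\theta=h_0(q)\,u\partial_u$.

The pullback $e'^*$ is injective on formal power series. Indeed, by the chain rule its kernel is a proper ideal stable under all partial derivatives. The vector fields $\theta$ and $\tilde\theta$ vanish at the origins, so they act on jets of each order. These actions have Jordan decompositions, compatible with each other and with $e'^*$. The semisimple part of $\tilde\theta$ is $u\partial_u$, because $(h_0-1)u\partial_u$ commutes with it and is nilpotent on jets. Thus the semisimple part $\theta_s$ of $\theta$, a formal vector field, satisfies
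\[
e'^*\circ\theta_s=u\partial_u\circ e'^* .
\]
In particular, its eigenvalues are nonnegative integers.

(1) Let $f_0$ be the component of $f$ in the kernel of $\theta_s$. Then $e'^*f_0$ is the component of $e'^*f$ in the kernel of $u\partial_u$, which is $f(e'(0,q))$. Write $g=g_1/g_2$ with $g_1,g_2$ holomorphic. By injectivity, $g_1=f_0g_2$ as formal series. Since completion is faithfully flat, $g_2$ divides $g_1$.

(2) The restriction of $e'^*(\dv\theta)$ to $\{u=0\}$ is $(a+1)h_0(q)$. It is constant, so $h_0=1$ and $\theta=\theta_s$. A formal series without constant term that is killed by $\theta$ pulls back to a series in $q$ that vanishes on $\{u=0\}$, and hence it is zero. So the eigenvalues $w_i$ of the linear part of $\theta$ are positive. By the Poincar\'e--Dulac theorem (Section 5 of \cite{IY}), $\theta$ is holomorphically equivalent to its normal form. This form is linear and diagonal because $\theta=\theta_s$. Then $x_i\circ e'=u^{w_i}c_i(q)$ with $c_i\neq0$, and the Jacobian of $e'$ is $u^{\sum w_i-1}$ times a function of $q$.
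\end{proof}

\begin{proof}[Proof of Proposition \ref{radial}]
Since $z$ is general, $e|_E$ has constant rank near $z$, and $p$ is a smooth point of $B$. We first put ourselves in the situation of Lemma \ref{local}. If $k=1$, take for $e'$ the germ of $e$ at $z$, and for $\theta$ a constant multiple of $\pi$.

Let $k=2$. The map $e$ is finite on each fiber, so it is an immersion on the line $E_q$ at $z$. Choose a function $y$ near $p$, with $y(p)=0$, such that $(u,y,q)$ are coordinates at $z$, where $E=\{u=0\}$. Then $\tilde\pi=hu\,\partial_y\wedge\partial_u$ for a unit $h$, and we scale $\pi$ so that $h(z)=1$. By (\ref{modular}),
\[
\tilde\eta(y)\equiv(a+1)h,\qquad\tilde\eta(u)\equiv0\pmod u .
\]
Hence $\eta(y)$ is a unit at $p$, and the lift of $\eta/\eta(y)$ is tangent to $E$ and to the fibers. Let $X'$ and $\cZ'$ be the germs defined by $y=0$ at $p$ and at $z$. The flows of $\eta/\eta(y)$ and of its lift give product decompositions of germs
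\[
X=X'\times\Delta,\qquad\cZ=\cZ'\times\Delta,\qquad E=E'\times\Delta,\qquad e=e'\times\mathrm{id},
\]
where $\Delta$ is a disc with coordinate $y$. Here $\partial_y$ is a section of $\cF$, and the map to $Q$ factors through $\cZ'$. The vector field $\theta=\pi(dy,\cdot)|_{X'}$ is tangent to $X'$ and lifts to $hu\partial_u$, so Lemma \ref{local} applies. As $\cF$ is invariant under the flow of $\partial_y$, the constant extension of $\theta$ to $X'\times\Delta$ is a section of $\cF$.

Suppose that $\dim B\geq k$. Then the points or curves $B_q=e(E_q)$ move with $q$. They define a nonconstant rational map from $Q$ to a Chow variety of a projective model of $B$. After shrinking $Q$, we find a nonconstant regular function $g$ on $Q$ such that $g(q)=g(q')$ whenever $B_q=B_{q'}$. We choose $z$ over this smaller $Q$.

If $e'(0,q)=e'(0,q')$, then $B_q=B_{q'}$. This is clear for $k=1$, and for $k=2$ the two irreducible curves share a disc. By the constant rank theorem, $g(q)=f(e'(0,q))$ for a holomorphic germ $f$. The first integral $g\circ\varphi$ does not depend on $y$, so it is holomorphic at $p$ by Lemma \ref{local} (1). Let $\Gamma\not\subset E$ be a line through $z$ in the fiber containing $z$. Since $e$ is \'etale along $\Gamma\setminus\{z\}$, the function $g\circ\varphi$ is holomorphic at every point of $e(\Gamma)$. This contradicts Lemma \ref{constant}.

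Thus $\dim B=k-1$, and $e'(0,q)=0$ for all $q$. Lemma \ref{local} (2) gives the remaining statements.
\end{proof}

\begin{proposition}\label{divisors}
We have $r=k+\sum w_i$. For each $i$, there is a section $s_i\in H^0(X,L^{w_i})$ whose divisor near $p$ is $\{x_i=0\}$ and whose pullback to a general fiber $\cZ_q$ has divisor $w_iE_q$.
\end{proposition}

\begin{proof}
Intersecting $K_\cZ=e^*K_X+aE$ with a line in a fiber gives $r=k+1+a=k+\sum w_i$.

Let $\PP(w)$ be the weighted projective space with weights $w_1,\dots,w_m$. A meromorphic first integral of $\cF$ at $p$ is independent of $y$ and invariant under $x_i\mapsto t^{w_i}x_i$. Letting $t$ tend to zero, we see that it is the quotient of the weighted initial forms of its numerator and denominator. So it is a rational function on $\PP(w)$, and it is constant if it is holomorphic at $p$. Hence, near $p$, the map $\varphi$ factors through a dominant rational map $\bar\varphi\colon\PP(w)\dashrightarrow Q$. It also follows that $p\notin e(\cZ\setminus E)$.

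We claim that $\bar\varphi$ is birational. The map $\cZ_q\to\Lambda_q$ is finite and birational, so it is the normalization. Its fiber over $p$ lies in $E_q$ and is a single point. Indeed, when $k=2$, the map $E_q\to B$ is birational because $e^*L\cdot E_q=1$, and $p$ is a smooth point of $B$. Therefore the germ of $\Lambda_q$ at $p$ is irreducible.

On the other hand, a point $[c]\in\PP(w)$ defines an irreducible germ of dimension $k$ at $p$. It is the curve $t\mapsto(t^{w_1}c_1,\dots,t^{w_m}c_m)$, multiplied by $\Delta$ if $k=2$. Distinct points define distinct germs. For $[c]$ outside a proper Zariski closed subset, this germ meets the dense Zariski open set over which $e$ is an isomorphism. It is then a branch of $\Lambda_{\bar\varphi([c])}$. So $\bar\varphi$ is generically injective, which proves the claim.

Consequently, for $j\neq i$, the germ $x_i^{w_j}/x_j^{w_i}$ is the germ of $g\circ\varphi$ for a rational function $g$ on $Q$. The zero divisor of $g\circ\varphi$ has a unique prime component $D_i$ through $p$, and the germ of $D_i$ at $p$ is $\{x_i=0\}$. Let $q$ be general. Then $g\circ\varphi$ is a unit at each point of $e(\cZ_q\setminus E_q)$, so $e^*D_i=w_iE$ near $\cZ_q$ by Proposition \ref{radial} (3). Intersecting with a line gives $\cO_X(D_i)\cong L^{w_i}$.
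\end{proof}

\section{Roots of the canonical bundle}\label{section3}

This section is independent of the previous one. It uses no positivity assumption.

\begin{proposition}\label{vanishing}
Let $X$ be a Moishezon manifold with $K_X\cong L^{-r}$, where $r\geq2$. Let $T$ be a projective manifold and let $H\subset\PP^k$ be a hyperplane, where $k\geq1$. Suppose that there is a birational map $\PP^k\times T\dashrightarrow X$ that contracts no prime divisor dominating $T$, except possibly $H\times T$. Then
\[
H^i(X,L^{-j})=0\qquad\text{for all $i$ and all $0<j<r$.}
\]
\end{proposition}

Fix $j$ and put $\kappa=j/r\in(0,1)$. Write $L=\cO_X(D)$, and choose a meromorphic form $\omega$ of top degree whose divisor on $X$ is $-rD$. A \emph{model} is a Moishezon manifold $Y$ with a birational map to $X$. On a model, let $K_Y=\sum_Pk_PP$ be the divisor of $\omega$, and set
\begin{equation}\label{rounding}
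G_Y=\sum_P\bigl(\lceil\kappa(k_P+1)\rceil-1\bigr)P,\qquad N_Y=\sum_{r\nmid k_P}P .
\end{equation}
If $r$ divides $k_P$, the coefficient of $P$ in $G_Y$ is $\kappa k_P$. In particular, $G_X=-jD$ and $N_X=0$. In general,
\begin{equation}\label{epsilon}
G_Y=\kappa K_Y+\sum_{P\subset N_Y}(\kappa-\varepsilon_P)P\qquad\text{with }0<\varepsilon_P\leq1 .
\end{equation}

\begin{lemma}\label{blowup}
Let $\sigma\colon Y'\to Y$ be the blowup of a model along a smooth center $W$ that has normal crossings with $N_Y$. Then $H^i(Y',\cO(G_{Y'}))\cong H^i(Y,\cO(G_Y))$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $W$ is connected of codimension $c\geq2$. Take local coordinates in which $W=\{z_1=\dots=z_c=0\}$ and $N_Y$ is a union of coordinate hyperplanes. For $l\leq c$, put $\varepsilon_l=\varepsilon_P$ if $\{z_l=0\}$ is a branch of a component $P$ of $N_Y$, and put $\varepsilon_l=\kappa$ otherwise. Let $F$ be the exceptional divisor. By (\ref{epsilon}),
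\[
\kappa(k_F+1)=\kappa\mult_WK_Y+\kappa c=\mult_WG_Y+\varepsilon_1+\dots+\varepsilon_c .
\]
Hence $G_{Y'}=\sigma^*G_Y+\nu F$ with $\nu=\lceil\varepsilon_1+\dots+\varepsilon_c\rceil-1$. Since $0\leq\nu\leq c-1$, we have $R\sigma_*\cO(\nu F)=\cO_Y$. The projection formula completes the proof.
\end{proof}

We use weak factorization in the following form.

\begin{theorem}[Theorem 0.3.1 of \cite{AKMW}]\label{factorization}
Let $Y_1$ and $Y_2$ be smooth proper algebraic spaces over $\CC$ with a common dense open subset $U$, whose complement in each is a simple normal crossing divisor. Then $Y_1\dashrightarrow Y_2$ is a composition of blowups and blowdowns along smooth centers that are disjoint from $U$ and have normal crossings with the complement of $U$.
\end{theorem}

\begin{lemma}\label{invariance}
The groups $H^i(Y,\cO(G_Y))$ are isomorphic for all models $Y$ on which $N_Y$ has simple normal crossings.
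\end{lemma}

\begin{proof}
Let $Y_1$ and $Y_2$ be two such models. Choose a common dense Zariski open set $U$ on which $\omega$ has no zeros or poles. By principalization, we can turn the complement of $U$ in $Y_l$ into a simple normal crossing divisor by blowups along smooth centers disjoint from $U$. The centers can be chosen to have normal crossings with the union of the exceptional divisors and the preimage of $N_{Y_l}$ (Section 1.2 of \cite{AKMW}). At each stage, this union contains the divisor $N$ of (\ref{rounding}). So these blowups do not change the cohomology, by Lemma \ref{blowup}.

Now apply Theorem \ref{factorization}. On every intermediate model, $N$ lies in the complement of $U$, so Lemma \ref{blowup} applies to every step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Let $Y=\PP^k\times T$ and $E=H\times T$. A prime divisor $P\neq E$ of $Y$ that dominates $T$ corresponds to a divisor of $X$, so $r$ divides $k_P$. All other prime divisors, except $E$, are pulled back from $T$. After blowing up $T$, we may therefore assume that $N_Y$ is contained in the union of $E$ and the pullback of a simple normal crossing divisor of $T$. By Lemma \ref{invariance},
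\[
H^i(X,L^{-j})\cong H^i(Y,\cO(G_Y)).
\]
Let $\Gamma$ be a line in a general fiber of $Y\to T$. Then $-(k+1)=K_Y\cdot\Gamma=k_E+rd$ for an integer $d$, and
\[
G_Y\cdot\Gamma=\lceil\kappa(k_E+1)\rceil-1+jd=\lceil-\kappa k\rceil-1\in\{-k,\dots,-1\}.
\]
Thus $\cO(G_Y)$ has no cohomology on any fiber $\PP^k$, and hence none on $Y$.
\end{proof}

\section{Characterization of projective space}\label{section4}

We return to the assumptions and notation of Section \ref{section2}. By Lemma \ref{Picard}, $H^i(X,\cO_X)=0$ for $i>0$. By Proposition \ref{linear leaves} (2), Proposition \ref{vanishing} applies with $T$ a smooth compactification of $Q$.

\begin{lemma}\label{index}
We have $r=n+1$ and $w_1=\dots=w_m=1$. In particular, $H^i(X,L^{-j})=0$ for all $i$ and all $1\leq j\leq n$.
\end{lemma}

\begin{proof}
The polynomial $\chi(X,L^t)$ has degree at most $n$, takes the value $1$ at $t=0$, and vanishes at $t=-1,\dots,-(r-1)$. So $r\leq n+1$. By Proposition \ref{divisors}, $r=k+\sum w_i\geq k+m=n+1$.
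\end{proof}

\begin{proposition}\label{base locus}
The common zero scheme $Z$ of $s_1,\dots,s_m\in H^0(X,L)$ is equal to $B$, and $(B,L|_B)\cong(\PP^{k-1},\cO(1))$.
\end{proposition}

\begin{proof}
Near $p$ we have $Z=B$, so $B$ is an irreducible component of $Z$. We first show that $ds_1,\dots,ds_m$ are independent at every point of $B$. For $k=1$, this is already known. For $k=2$, we use a subadjunction argument of the kind found in \cite{Na91}.

The normalization of $B$ is $\PP^1$, and $L$ has degree one on it. Near a point of $B$, trivialize $L$ and let $\zeta$ be the vector field whose contraction with a volume form is $ds_1\wedge\dots\wedge ds_{n-1}$. It kills every $s_i$. Its flow therefore preserves $Z$ and the component $B$, and $\zeta$ lifts to the normalization of $B$. Along $B$, these local vector fields glue to a section of
\[
T_X\otimes K_X\otimes L^{n-1}=T_X\otimes L^{-2}.
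\]
Their lifts glue to a section of $T_{\PP^1}\otimes\cO(-2)\cong\cO_{\PP^1}$. This section is nonzero over $p$, so it vanishes nowhere. If $\zeta$ vanished at a point of $B$, the lifted flow would fix the finitely many points above it, and the lift would vanish there. Hence $\zeta$ has no zero on $B$, as required.

So in both cases $B\cong\PP^{k-1}$, and $Z$ is the disjoint union of $B$ and a closed subscheme $Z'$. Consider the Koszul complex of $s_1,\dots,s_m$, placed in degrees $-m,\dots,0$:
\[
\mathcal K\colon\quad L^{-m}\longrightarrow\cdots\longrightarrow\wedge^2\CC^m\otimes L^{-2}\longrightarrow\CC^m\otimes L^{-1}\longrightarrow\cO_X .
\]
Since $m\leq n$, Lemma \ref{index} gives $\mathbb H^0(X,\mathcal K)=H^0(X,\cO_X)=\CC$. The complex is exact outside $Z$. Thus, for disjoint open neighborhoods $V$ of $B$ and $V'$ of $Z'$,
\[
\mathbb H^0(X,\mathcal K)=\mathbb H^0(V,\mathcal K)\oplus\mathbb H^0(V',\mathcal K).
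\]
The augmentation $\mathcal K\to\cO_Z$ sends the class of $1$ to $1$. So the first summand is nonzero, and the second is nonzero unless $Z'$ is empty. Therefore $Z'$ is empty.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a Moishezon manifold of dimension $n$ and Picard number one. Let $\cF$ be a foliation of rank $k\in\{1,2\}$, where $k<n$. Suppose that $\det\cF\cong A^{\iota}$ for a big line bundle $A$ and an integer $\iota\geq k$. Then $\iota=k$, $(X,A)\cong(\PP^n,\cO(1))$, and $\cF$ is given by the projection from a linear subspace $\PP^{k-1}$.
\end{theorem}

\begin{proof}
By Proposition \ref{algebraic} (1), $\Pic(X)=\ZZ L$ and $A$ is a positive power of $L$. We treat $k=1$ first and then $k=2$. In the second case, the first shows that $T_X$ has no subsheaf $L^j$ with $j\geq2$, because its saturation would be a foliation of rank one. So Proposition \ref{algebraic} (2) applies in both cases, and the assumptions of Section \ref{section2} hold. Proposition \ref{linear leaves} gives $\det\cF=L^k$. Hence $A=L$ and $\iota=k$.

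By Proposition \ref{base locus}, $\mathcal K\otimes L$ is a resolution of $L|_B$. Its terms in degrees at most $-2$ have no cohomology by Lemma \ref{index}, and its term in degree $-1$ is $\cO_X^{\oplus m}$. We obtain an exact sequence
\[
0\longrightarrow\CC^m\longrightarrow H^0(X,L)\longrightarrow H^0(\PP^{k-1},\cO(1))\longrightarrow0 .
\]
Thus $h^0(X,L)=m+k=n+1$, and $L$ has no base point on $B$. It has none outside $B$ by Proposition \ref{base locus}.

The resulting morphism $X\to\PP^n$ is generically finite because $L$ is big. Its Jacobian is a nonzero section of $K_X\otimes L^{n+1}\cong\cO_X$. So the morphism is \'etale, and hence an isomorphism. Finally, by Proposition \ref{divisors}, the ratios $s_i/s_j$ are constant on the general leaves. Therefore $\cF$ is given by the projection from $B$.
\end{proof}

\begin{corollary}\label{vector fields}
Let $X$ be a compact complex manifold of dimension $n\geq2$ in Fujiki's class $\mathcal C$ with $b_2(X)=1$. Each of the following conditions implies $X\cong\PP^n$.
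\begin{enumerate}
\item[\rm(1)] $H^0(X,T_X\otimes A^{-1})\neq0$ for a big line bundle $A$.
\item[\rm(2)] A nonzero holomorphic vector field on $X$ vanishes on a hypersurface.
\item[\rm(3)] $n\geq3$, and $X$ has a holomorphic Poisson structure of generic rank two whose zero divisor has at least two components, counted with multiplicity.
\end{enumerate}
\end{corollary}

\begin{proof}
The Hodge decomposition holds on $X$, so $b_2(X)=1$ gives $h^{2,0}(X)=0$. A K\"ahler model of $X$ is then projective, and $X$ is Moishezon of Picard number one. For (1), apply Theorem \ref{main} to the saturation of the image of $A$ in $T_X$. Condition (2) is a special case of (1).

In (3), the symplectic foliation has determinant $\cO_X(D)$, where $D$ is the zero divisor. By Proposition \ref{algebraic} (1), $\Pic(X)=\ZZ L$. Thus $\cO_X(D)=L^\iota$ with $\iota\geq2$, and Theorem \ref{main} applies.
\end{proof}

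\begin{example}
Neither hypothesis on $X$ can be dropped from Corollary \ref{vector fields}. On the blowup of $\PP^n$ at a point, the Euler vector field centered at that point vanishes on the hyperplane at infinity, which is big; here $b_2=2$. On the Hopf surface $(\CC^2\setminus\{0\})/(x\sim2x)$, the vector field $x_1\partial_{x_1}$ vanishes on an elliptic curve. Blowing up a point of this curve gives a surface with $b_2=1$, outside the class $\mathcal C$, that satisfies (2).
\end{example}

\begin{remark}
Corollary \ref{vector fields} contains Siu's theorem (\cite{Si}). Let $\mathcal X$ be a smooth proper family over a disc with $X_t\cong\PP^n$ for $t\neq0$, where $n\geq2$. By semicontinuity, $-K_{X_0}$ is big. So $X_0$ is Moishezon with $b_1=0$ and $b_2=1$, and $H^1(X_0,\cO)=H^2(X_0,\cO)=0$. Hence the hyperplane class comes from a line bundle $\mathcal L$ on $\mathcal X$. Semicontinuity again gives $H^0(X_0,T_{X_0}\otimes\mathcal L^{-1})\neq0$, so $X_0\cong\PP^n$.
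\end{remark}

\begin{remark}\label{higher rank}
The assumption $k\leq2$ is essential to our proof of Proposition \ref{linear leaves}. A normal Moishezon surface has a projective resolution with relatively nef canonical class, and this is what makes the divisor $E$ effective. In higher dimension such a resolution need not exist. We do not know whether Theorem \ref{main} holds for $3\leq k<n$.
\end{remark}

\end{document}
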